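\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\ff}{\mathfrak f}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

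\begin{document}

\title[Order in lattice systems with electrostatic interactions]{Low-temperature order in classical and quantum lattice systems with Coulomb and multipole interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Electrostatic lattice sums identify the periodic arrangement of charges and multipoles with the lowest energy. Whether this arrangement survives thermal and quantum fluctuations is a separate question. Pirogov--Sinai theory answers it for rapidly decaying interactions, but the Coulomb and dipole kernels are not summable, and the known proofs of order for them require a reflection symmetry. In this work, we prove long-range order and first-order transitions for three-dimensional lattice systems with the full electrostatic interaction, at all sufficiently low temperatures including zero, and under arbitrary small local quantum perturbations that conserve charge. We assume finitely many neutral periodic ground states, a local Peierls condition, and the existence of charged defects of finite energy. No symmetry beyond translations is needed, and the interaction need not be weak. As applications, we show that a nondegenerate unique minimum of an Epstein zeta function in its wave vector implies ionic order and a first-order sublimation transition, and we establish ferroelectric order for dipoles on cubic lattices in the presence of charge carriers. The proof uses no expansion. Each ordered region is screened by carriers, and random translates of it are assembled into a trial state whose entropy is controlled by strong subadditivity.
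\end{abstract}

\maketitle

\section{Introduction}

The electrostatic energy of a crystal is a lattice sum over the Coulomb kernel and its derivatives. These are combinations of the anisotropic power laws $z^\alpha/|z|^\nu$, and for charges and dipoles their sums do not converge absolutely. Buchheit and Busse \cite{BB} recently determined the analytic structure of such sums and showed how to evaluate them stably. Comparing their values is the standard way to predict crystal structures. Examples are Born's problem of the optimal distribution of charges on a lattice \cite{BK}, the minimization of the Epstein zeta function among three-dimensional lattices \cite{LW,QCHL}, and the classification of dipolar order \cite{Batle}.

All of these comparisons concern static configurations. The question behind them is whether the arrangement with the lowest lattice sum is the one that the system adopts when its charges can move. We prove that it is, for a general class of systems.

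\begin{remark*}[Notation]
Throughout, $\Lambda=A\Z^3$ is a lattice with reciprocal lattice $\Lambda^*$ and cell volume $V_\Lambda$. We identify $z\in\Lambda$ with the cell $z+A[0,1]^3$, and measure distances between cells in the maximum norm of the lattice coordinates. The number of cells in a set $U$ is $|U|$. We write $\Ent$ for the Shannon or von Neumann entropy, and $\pi_U$ for the restriction of a state $\pi$ to $U$.
\end{remark*}

The lattice sums that enter our applications are the following.

\begin{definition}[Anisotropic Epstein zeta function \cite{BB}]
For a multi-index $\alpha$ and $y\in\R^3$, the function $Z_{\Lambda,\nu,\alpha}(y)$ is the meromorphic continuation in $\nu$ of
\[
\sum_{z\in\Lambda\setminus\{0\}}e^{-2\pi i y\cdot z}\,\frac{z^\alpha}{|z|^\nu},\qquad \operatorname{Re}\nu>3+|\alpha| .
\]
\end{definition}

This function is real analytic in $y\notin\Lambda^*$. Near $y=0$ it is the Fourier transform of the kernel, divided by $V_\Lambda$, plus an analytic function \cite[Sec.~2]{BB}. For the Coulomb kernel the singular part is $1/(\pi V_\Lambda|y|^2)$.

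For short-range forces, the passage from ground states to low-temperature phases is the theory of Pirogov and Sinai \cite{PS,Zah}. It was extended to small quantum perturbations in \cite{BKU,DFF}, and a different approach to quantum symmetry breaking was recently given in \cite{YL}. Power laws are covered if they decay fast enough \cite{Park}, or if they are summable and ferromagnetic \cite{ABEH}. Slow tails can destroy order: an arbitrarily weak repulsion $|z|^{-\nu}$ with $d<\nu\le d+1$ excludes spontaneous magnetization in dimension $d$ \cite{BCK}. For Coulomb and dipole forces, order has been proved by reflection positivity \cite{FILS,FS}, which needs mirror planes and interactions of a particular sign. Expansion methods for Coulomb systems treat the plasma phase \cite{BF}. To our knowledge, no general theorem on ordered phases has been available for these forces, even for classical systems.

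Our main result, Theorem~\ref{thm:main}, provides one. It applies to cells that carry arbitrary charges and multipoles, on any lattice, and it covers classical and quantum systems together. Among its consequences are ionic order on an open set of lattices, most of which have no mirror plane, and ferroelectric order in the presence of the full dipole interaction.

The hypothesis that charged defects exist is used in an essential way, although their energy may be arbitrarily large. We therefore do not treat magnetic dipoles on their own. Continuous spins and planar lattices with the kernel $1/|z|$ are not covered either.

The difficulty is that a domain wall cannot be removed by a local operation. The regions on its two sides need not be related by a symmetry, and changing either of them alters the electric field everywhere. We never remove a wall. Instead, we show that the free energy of any mostly ordered region is at least its volume times the equilibrium free energy density, up to a surface term that is much smaller than the cost of a wall. For this we cover space with random translates of the region, as in Matheron's dead leaves model \cite{Mat}. The resulting entropy is bounded by Shearer's inequality, which has been used differently to prove long-range order, for instance in \cite{PeSp}. The tiles are decoupled by screening, an idea from the theory of the thermodynamic limit \cite{LL} and of Coulomb gases \cite{RS}. Here the screening has to be done with bounded integer charges, and it has to disturb a quantum state only in proportion to the surface.

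This work is organized as follows. Section~\ref{sec:model} introduces the systems and states the main result. In Section~\ref{sec:local} we derive the bound on the free energy of an ordered region. In Section~\ref{sec:order} we decompose the equilibrium state into such regions and prove the theorem. Section~\ref{sec:appl} contains the applications and Section~\ref{sec:outlook} our conclusions. Auxiliary statements are proved in the appendices.

\section{Electrostatic lattice systems}\label{sec:model}

We first define the class of Hamiltonians, then state the main result, and finally fix the notation for its proof.

\subsection{Hamiltonians}
An Ewald splitting writes the electrostatic energy as a rapidly decaying interaction plus the field energy of smeared charges. We take this form as our starting point, and verify it for point charges and point dipoles in Section~\ref{sec:appl}. After enlarging the cell, finitely many periodic ground states can be taken to be constant.

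\begin{definition}[Electrostatic lattice system]\label{def:system}
Let $\cS$ be a finite set of cell states, let $\emptyset\ne\cA\subseteq\cS$ and let $\gamma>0$. For $s\in\cS$ let $g_s$ be a real Schwartz function on $\R^3$ with integer charge $q(s)=\int g_s$, and for $\sigma\in\cS^\Lambda$ put
\[
\rho_\sigma=\sum_{z\in\Lambda}g_{\sigma_z}(\cdot-z).
\]
Let $h_z$ be the translates of a function $h_0\ge0$ on $\cS^\Lambda$ with
\begin{equation}\label{eq:local}
|h_0(\sigma)-h_0(\sigma')|\le C\sum_{y}w(y)\,\one[\sigma_y\ne\sigma'_y],\qquad w(y)=(1+|y|)^{-20}.
\end{equation}
These data form an electrostatic lattice system if the following holds.
\begin{enumerate}[(H1)]
\item (Ground states) If $\sigma$ is constant with value in $\cA$, then $h_0(\sigma)=0$ and $\rho_\sigma=0$.
\item (Peierls condition) There is $c>0$ such that $h_0(\sigma)\ge c$ if $\sigma_0\notin\cA$, or if $\sigma_0\ne\sigma_{Ae_i}\in\cA$ for some $i\in\{1,2,3\}$.
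\item (Carriers) There are states $s_\pm\in\cS$ with $q(s_\pm)=\pm1$.
\end{enumerate}
\end{definition}

We work on the torus $\T=\Lambda/M\Lambda$ and extend configurations periodically. A configuration is neutral if $\sum_{z\in\T}q(\sigma_z)=0$. Its electric field $E=E_\sigma$ is the gradient of a periodic potential and satisfies $\dv E=\rho_\sigma$. This is the usual conducting boundary condition. Among all periodic fields with the same divergence, $E$ has the least $L^2$ norm.

The neutral configurations span a subspace of $\bigotimes_{z\in\T}\mathbb C^{\cS}$, and all states below are supported on it. Functions of $\sigma$ act as diagonal operators, and probabilities refer to the diagonal of a state. The Hamiltonian is
\[
H=\sum_{z\in\T}H_z,\qquad H_z=h_z+\gamma\int_z|E|^2+\psi_z+Q_z .
\]
Here $\psi_z$ and $Q_z$ are the translates of a classical and a quantum perturbation. We say that they have \emph{size at most $\eps$} if $|\psi_0|\le\eps$, if $\psi_0$ satisfies \eqref{eq:local} with $C=\eps$, and if $Q_0$ is a Hermitian operator of norm at most $\eps$ that acts on the $27$ cells around $0$ and conserves their total charge. We write $\langle\cdot\rangle_M$ for the Gibbs state at temperature $T$. For $T=0$ it is the normalized trace over the ground states.

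\subsection{Main result}

\begin{theorem}[Order in electrostatic lattice systems]\label{thm:main}
For every electrostatic lattice system and every $\delta>0$ there are $\eps>0$ and an integer $L$ such that the following holds as $M\to\infty$ along multiples of $L$.
\begin{enumerate}[(i)]
\item (Long-range order) If $0\le T\le\eps$ and the perturbations have size at most $\eps$, then
\[
\liminf_{M\to\infty}\ \big\langle\one[\sigma_0=\sigma_z\in\cA]\big\rangle_M\ge1-\delta\qquad\text{for all }z\in\Lambda .
\]
\item (First-order transition) Let $\cA$ be the disjoint union of nonempty sets $\cA_1$ and $\cA_2$. Let $O\colon\cS\to[0,1]$ equal $1$ on $\cA_1$ and $0$ on $\cA_2$, and let $\psi_z=\lambda O(\sigma_z)$. If $T,\|Q_0\|\le\eps^2$, then every limit point of the free energy per cell, as a function of $\lambda\in(-\eps,\eps)$, has a point at which its derivative jumps by at least $1-\delta$.
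\end{enumerate}
\end{theorem}

\subsection{Blocks and local free energies}
The proof has three parameters, chosen in the order $\eta$ small, $L$ large, $\eps$ small. Each is fixed after the preceding ones, and none depends on $M$. The constants $c,C>0$ depend only on the data in Definition~\ref{def:system}. Further dependences are shown as subscripts.

We divide $\T$ into \emph{blocks} of $L^3$ cells. Distances between blocks are measured in units of blocks, and blocks at distance one are \emph{adjacent}. For a union of blocks $V$, let $\#V$ be its number of blocks and $\partial V$ the set of its blocks that are adjacent to a block outside $V$. A block has \emph{label} $a\in\cA$ if at most $\eta L^3$ of its cells differ from $a$. If there is no such $a$, it has label $0$.

For a state $\pi$ we put
\[
\cF(\pi;V)=\sum_{z\in V}\pi(H_z)-T\Ent(\pi_V),\qquad \ff=\frac1{|\T|}\min_\pi\cF(\pi;\T).
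\]
The minimum is attained by the Gibbs state, and a constant configuration shows that $\ff\le2\eps$.

\section{Free energy of an ordered region}\label{sec:local}

The goal of this section is Proposition~\ref{prop:region}, which compares $\cF(\pi;V)$ with $\ff|V|$ for a region $V$ of arbitrary shape. We collect two tools in Section~\ref{sec:tools}, glue pieces of different states in Section~\ref{sec:glue}, and apply this to a random tiling in Section~\ref{sec:leaves}.

\subsection{Fields and rounding}\label{sec:tools}
Write $e_z=\sup_{x\in z}|E(x)|$. The next two lemmas are proved in Appendix~\ref{app:field}.

\begin{lemma}[Regularity of the field]\label{lem:field}
Let $\sigma$ be neutral.
\begin{enumerate}[(a)]
\item We have $|\nabla^2E|\le C$.
\item Let $B$ be a block with $\|E\|_{L^2(B)}\le3L^{9/8}$. Then $|E|\le CL^{2/3}$ on $B$, $|E(x)|\le C(L+\dist(x,B))^2$ for all $x$, and $\sum_{z\in B}(e_z+e_z^3)\le\eta L^3$.
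\item Let $v_z(y)$ be the largest change of $E$ on the cell $y$ that can be caused by altering the $27$ cells around $z$ while keeping their total charge. Then $\sum_zv_z(y)^2\le C$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Dependent rounding \cite{Sri}]\label{lem:round}
Let $j_z$ be finitely many real numbers with integer sum. There are random integers $n_z\in\{\lfloor j_z\rfloor,\lceil j_z\rceil\}$ with $\sum n_z=\sum j_z$, $\EE n_z=j_z$, and $\operatorname{Cov}(n_z,n_{z'})\le0$ for $z\ne z'$.
\end{lemma}

We also need a way of observing the field. Let $\varphi(\sigma)=\sum_z\varphi_z(\sigma_z)$ be additive over cells, with values in a Euclidean space. Let $p$ be a product of even, compactly supported probability densities with smooth square roots. The \emph{soft measurement} of $\varphi$ has the diagonal Kraus operators $\sqrt{p(\xi-\varphi(\sigma))}$. Its outcome $\xi$ is $\varphi(\sigma)$ plus independent noise with density $p$. Every linear functional of $E$ is additive over cells.

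\subsection{Gluing by screening}\label{sec:glue}

\begin{lemma}[Gluing]\label{lem:glue}
Let $a\in\cA$, and let $\T$ be partitioned into tiles $U$ that are unions of blocks. For each tile let $\pi^U$ be a state on $\T$, and let $\beta_U$ be the expected number of blocks of $\partial U$ whose label under $\pi^U$ is not $a$. Then
\[
\ff|\T|\le\sum_U\Big(\cF(\pi^U;U)+CL^2\big(\eta\,\#\partial U+\beta_U\big)\Big).
\]
\end{lemma}

\begin{proof}
We construct a trial state that is a product over the tiles. Fix a smooth function $u$ with integral one, supported in the interior of the cell $0$, and let $u_z$ be its translates. By (H1), $q(a)=0$. A Schwartz function with vanishing integral is the divergence of a Schwartz field, so
\[
g_s-g_a=q(s)u+\dv P_s,\qquad P_a=0 .
\]
Put $P_z=P_{\sigma_z}(\cdot-z)$ and $D=E-\sum_zP_z$. By (H1) again,
\begin{equation}\label{eq:gauss}
\dv D=\sum_zq(\sigma_z)u_z .
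\end{equation}
Each tile $U$ is treated in its own copy of the system, which is prepared in the state $\pi^U$.

\medskip\noindent\emph{Step 1: Measurements.}
By Lemma~\ref{lem:field}(a), the piecewise affine fields on a fine grid in a block $B$ form a finite-dimensional subspace of $L^2(B)$ that contains an element within distance one of $E|_B$, for every $\sigma$. To \emph{test} $B$, we measure the projection of $E$ onto this subspace softly, with noise of norm at most one. We call $B$ \emph{strong} if the outcome has norm larger than $2L^{9/8}$, and \emph{weak} otherwise. Thus $\|E\|_{L^2(B)}\ge L^{9/8}$ for strong blocks, and Lemma~\ref{lem:field}(b) applies to weak ones.

We test all blocks of $\partial U$, and then successively every untested block of $U$ that is adjacent to a strong one. Let $R$ be the set of strong blocks, and put
\[
U'=U\setminus R,\qquad b=\#\partial U+\#R .
\]
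At most $Cb$ blocks are tested, and all blocks of $\partial U'$ are weak. Choose an integer $t\in[L/4,L/2]$ uniformly at random and let
\[
K=\{z\in U':\dist(z,\T\setminus U')>t\}.
\]
These are the cells that we keep. The boundary $\partial K$ consists of at most $CL^2b$ cell faces $f$, which lie in weak blocks, and $|U\setminus K|\le CL^3b$.

Next we measure the total charge $q_K$ in $K$ exactly. Finally we measure the outward fluxes $\Phi_f$ of $D$ through the faces of $\partial K$ softly, with independent noises $\xi_f\in[-\eta,\eta]$. By \eqref{eq:gauss} we have $\sum_f\Phi_f=q_K$, so the outcomes determine the average $\bar\xi$ of the noises. Hence they determine
\[
\widehat\Phi_f=\Phi_f+r_f,\qquad r_f=\xi_f-\bar\xi,\qquad\text{and we have}\quad\sum_f\widehat\Phi_f=q_K .
\]

\medskip\noindent\emph{Step 2: The trial state.}
Let $z(f)$ be the cell outside $K$ that has the face $f$. The \emph{column} of $f$ consists of $l_f=1+\lceil6|\widehat\Phi_f|\rceil$ consecutive cells, starting at $z(f)$ and running away from $f$. By Lemma~\ref{lem:field}(b), $l_f\le CL^{2/3}$, so the column lies in $U$. The face $f$ lies on the boundary of the $t$-neighbourhood of a block outside $U'$. The column stays in this neighbourhood and therefore avoids $K$. Faces with the same outward normal lie on planes that are multiples of $L$ apart, so a cell belongs to at most six columns.

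Let $j_z$ be the sum of $-\widehat\Phi_f/l_f$ over the columns containing $z$. Then $|j_z|\le1$ and $\sum_zj_z=-q_K$. Round these numbers to $n_z\in\{0,\pm1\}$ by Lemma~\ref{lem:round}. On $K$ we keep the state that results from the measurements. We put a cell of $U\setminus K$ into the state $s_\pm$ if $n_z=\pm1$, and into the state $a$ otherwise. The tile is then neutral. The trial state is the product of these states, averaged over all outcomes.

All measurements were diagonal. A configuration $\sigma'$ of the trial state can therefore be sampled by drawing independent configurations $\sigma=\sigma^U$ from the diagonals of the $\pi^U$, performing the construction classically, and putting $\sigma'=\sigma^U$ on each $K$.

The errors will be expressed through
\[
X=\eta\,|\partial K|+\sum_{z\in\T}\Omega(z)\big(\one[\sigma_z\ne a]+e_z+e_z^3\big),\qquad\Omega(z)=(1+\dist(z,\partial K))^{-15},
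\]
where $|\partial K|$ is the number of faces. If $z$ lies in a block of $\partial U'$, then the average of $\Omega(z)$ over $t$ is at most $C/L$. By Lemma~\ref{lem:field}(b), such a block contributes at most $C\eta L^2$ if it has label $a$, and at most $CL^2$ otherwise. All other cells are at distance at least $L/4-1$ from $\partial K$. By the growth bound in Lemma~\ref{lem:field}(b), they contribute at most $CL^{-6}|\partial K|$. Every block of $\partial U'$ belongs to $\partial U$ or is adjacent to $R$, and so
\begin{equation}\label{eq:X}
\EE X\le CL^2\big(\eta\,\#\partial U+\beta_U+\EE\#R\big).
\end{equation}
Put $d_f=\eta+\sup_f|D|$. Since $\sum_z|P_z|$ is bounded and $P_z=0$ for $\sigma_z=a$,
\begin{equation}\label{eq:df}
\sum_z|j_z|\le C\sum_fd_f\le C\sum_f(d_f+d_f^3)\le CX .
\end{equation}

\medskip\noindent\emph{Step 3: Field energy.}
There is a field $G_f$, supported in the column of $f$, whose normal component agrees with that of $D$ on $f$ and vanishes on the rest of the boundary of the column, such that inside the column
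\[
\dv G_f=r_fu_{z(f)}-\frac{\widehat\Phi_f}{l_f}\sum_{z\text{ in the column}}u_z,\qquad\|G_f\|_2^2\le Cl_fd_f^2 .
\]
Indeed, the right-hand side of the first equation has integral $-\Phi_f$. We prescribe the appropriate constant flux on each inner face and solve a Neumann problem in each cell. Define
\[
Y_U=\one_{\T\setminus K}\sum_{z\in K}P_z-\one_K\sum_{z\notin K}P_z+\sum_fG_f+\sum_{z\in U:\,n_z=\pm1}P_{s_\pm}(\cdot-z).
\]
Then \eqref{eq:gauss} gives
\[
\rho_{\sigma'}=\sum_U\Big(\dv(\one_KE+Y_U)+\sum_z(n_z-j_z)u_z-\sum_fr_fu_{z(f)}\Big).
\]
Let $W=\sum_U\one_KE$ and $Y=\sum_UY_U$. Let $Z_1$ and $Z_2$ be the periodic gradient fields generated by the last two terms, which are both neutral. By the minimality of gradient fields,
\[
\|E_{\sigma'}\|_2^2\le\|W+Y+Z_1+Z_2\|_2^2 .
\]

We estimate the terms of this square. Given the configurations $\sigma^U$ and the sets $K$, the fields $Z_i$ have mean zero, so their products with $W$ vanish in expectation.

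A neutral charge $\sum_ic_iu_{z_i}$ has field norm $\sum c_ic_jG(z_i-z_j)$, where $G$ is a smeared Green function of the torus. In three dimensions $G$ is bounded uniformly in $M$. By neutrality we may add a constant to it, so that $0\le G\le C$. The variables $n_z-j_z$ have nonpositive covariances, and so do the $r_f$. Hence only the variances need to be counted, and \eqref{eq:df} gives $\EE\|Z_i\|_2^2\le C\sum_U\EE X$.

The terms of $Y$ that contain a field $P$ are uniformly bounded, even after summation over the tiles. Their expected $L^1$ norm is at most $C\sum_U\EE X$. The fields $G_f$ have bounded overlap, so \eqref{eq:df} yields $\EE\|Y\|_2^2\le C\sum_U\EE X$.

On a kept set $K$ all fields $G_f$ vanish, and the remaining terms of $Y$ are centred outside $K$. Thus $|Y|\le C\Omega$ on $K$, and $|\int W\cdot Y|\le C\sum_UX$.

Finally, $W$ omits the field in the strong blocks. Altogether,
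\begin{equation}\label{eq:fieldbound}
\EE\|E_{\sigma'}\|_2^2\le\sum_U\EE\Big(\int_U|E_{\sigma^U}|^2-L^{9/4}\#R+CX\Big).
\end{equation}

\medskip\noindent\emph{Step 4: Short-range energy.}
For $z$ in the kept set $K$ of the tile $U$, \eqref{eq:local} gives
\[
h_z(\sigma')\le h_z(\sigma^U)+C\sum_{y\notin K}w(z-y)\big(\one[\sigma^U_y\ne a]+\one[\sigma'_y\ne a]\big).
\]
For $z\in U\setminus K$ we compare with the constant configuration $a$, and obtain
\[
h_z(\sigma')\le C\sum_yw(z-y)\one[\sigma'_y\ne a],\qquad\text{while}\quad h_z(\sigma^U)\ge0 .
\]
A cell $y$ with $\sigma'_y\ne a$ is a carrier or lies in a kept set. In the second case it appears in these sums only together with cells $z$ outside that set, and their weights add up to at most $C\Omega(y)$. The expected total error is therefore at most $C\sum_U\EE X$. The same argument applies to $\psi_z$ on the kept sets. On $U\setminus K$ the terms $\psi_z$ change by at most $2\eps$ each.

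\medskip\noindent\emph{Step 5: Quantum energy.}
The terms $Q_z$ that are not supported in a kept set contribute at most $C\eps L^3b$ per tile, before and after the replacement. It remains to bound the effect of Step~1 on $\sum_z\pi^U(Q_z)$.

Let $p(\omega|\sigma)$ be the law of the full record of outcomes. The measurements multiply the matrix element $\pi^U_{\sigma\sigma'}$ by $\kappa=\int\sqrt{p(\omega|\sigma)p(\omega|\sigma')}\,d\omega$. Let $\kappa_i$ be the corresponding overlap for the $i$-th measurement, given the earlier outcomes $\omega_{<i}$. Telescoping gives
\[
1-\kappa=\sum_i\int\sqrt{p(\omega_{<i}|\sigma)p(\omega_{<i}|\sigma')}\,(1-\kappa_i)\,d\omega_{<i}.
\]
By positivity of $\pi^U$,
\[
2|\pi^U_{\sigma\sigma'}|\sqrt{p(\omega_{<i}|\sigma)p(\omega_{<i}|\sigma')}\le\pi^U_{\sigma\sigma}\,p(\omega_{<i}|\sigma)+\pi^U_{\sigma'\sigma'}\,p(\omega_{<i}|\sigma').
\]
Thus $\pi^U(Q_z)$ changes by at most $C\eps\,\EE\sum_i\max_{\sigma'}(1-\kappa_i)$, where $\sigma'$ ranges over the boundedly many configurations that $Q_z$ can connect to $\sigma$.

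For a soft measurement, $1-\kappa_i\le C_{\eta,L}|\varphi(\sigma)-\varphi(\sigma')|^2$. The sum of this over $z$ is at most $C_{\eta,L}$ per tested block and per face, by Lemma~\ref{lem:field}(c) and the decay of $P_s$. For the measurement of $q_K$ we have $\kappa_i=1$ unless the support of $Q_z$ meets both $K$ and its complement. The total change is therefore at most $C_{\eta,L}\,\eps\,\EE b$.

\medskip\noindent\emph{Step 6: Entropy.}
Averaged over its outcomes, a soft measurement multiplies matrix elements by a positive definite function of $\varphi(\sigma)-\varphi(\sigma')$. Only pairs that agree outside $U$ enter the reduced state on $U$. For such pairs this difference does not depend on the cells outside $U$, because $\varphi$ is additive. So the measurement acts on the reduced state as an average of diagonal unitaries and does not lower its entropy. The same holds for the measurement of $q_K$.

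The choice of each measurement depends only on $t$ and on the verdicts, strong or weak, of the earlier tests. Conditioning on one verdict lowers the expected entropy by at most $\log2$. Hence, given $t$ and all verdicts, the expected entropy of $U$ after Step~1 is at least $\Ent(\pi^U_U)-C\,\EE b$. Replacing the cells of $U\setminus K$ changes it by at most $2|U\setminus K|\log|\cS|$, and averaging can only raise it. The trial state therefore has entropy at least $\sum_U(\Ent(\pi^U_U)-CL^3\,\EE b)$.

\medskip
Adding Steps 3 to 6 and using $T\le\eps$, we obtain
\[
\ff|\T|\le\sum_U\Big(\cF(\pi^U;U)+C\,\EE X-\gamma L^{9/4}\,\EE\#R+C_{\eta,L}\,\eps\,\EE b\Big).
\]
We insert \eqref{eq:X}. For large $L$ and small $\eps$, the negative term absorbs all multiples of $\EE\#R$, and $C_{\eta,L}\,\eps\le\eta L^2$.
\end{proof}

\subsection{Random tilings}\label{sec:leaves}
A general region does not tile space, but the visible parts of its random translates do.

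\begin{proposition}[Free energy of an ordered region]\label{prop:region}
Let $\pi$ be a state, let $a\in\cA$ and let $V$ be a nonempty union of blocks. Suppose that all blocks of $\partial V$ almost surely have label $a$, and let $\theta\,\#V$ be the expected number of blocks in $V$ with another label. Then
\[
\cF(\pi;V)\ge\ff|V|-C(\eta+\theta)L^2\,\#\partial V .
\]
\end{proposition}

\begin{proof}
Let $\tau_1,\tau_2,\dots$ be independent uniform translations of $\T$ that preserve the blocks. Let $U_i\subseteq V$ consist of the blocks $B$ such that $B+\tau_i$ is not contained in any $V+\tau_j$ with $j<i$. Almost surely, the sets $U_i+\tau_i$ partition $\T$. Define a measure on the nonempty subsets of $V$ by
\[
\mathsf m=\frac{|V|}{|\T|}\sum_{i\ge1}\operatorname{Law}(U_i).
\]
For blocks $B$ and $B'=B+v$ of $V$, summing a geometric series gives
\begin{equation}\label{eq:leaves}
\mathsf m(B\in U)=1,\qquad\mathsf m(B,B'\in U)=\frac{\#V}{\#(V\cup(V+v))}.
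\end{equation}
If $B$ and $B'$ are adjacent, the second quantity is at least $1-s$, where $s=\#\partial V/\#V$. Hence $\mathsf m(B\in\partial U)\le Cs$ for $B\notin\partial V$. It follows that
\[
\int\#\partial U\,d\mathsf m\le C\,\#\partial V,\qquad\int\beta_U\,d\mathsf m\le C\theta\,\#\partial V .
\]
We apply Lemma~\ref{lem:glue} to the tiles $U_i+\tau_i$ and the corresponding translates of $\pi$. Taking the expectation over the translations yields
\[
\ff|V|\le\int\cF(\pi;U)\,d\mathsf m+C(\eta+\theta)L^2\,\#\partial V .
\]
By the first identity in \eqref{eq:leaves}, the energies integrate to the energy of $V$. For the entropies, order the blocks and write $U_{<B}$ for the blocks of $U$ that precede $B$. The chain rule and strong subadditivity \cite{LR} give
\[
\Ent(\pi_U)=\sum_{B\in U}\Ent(B\,|\,U_{<B})\ge\sum_{B\in U}\Ent(B\,|\,V_{<B}).
\]
Integrating, we find $\int\Ent(\pi_U)\,d\mathsf m\ge\Ent(\pi_V)$, which is Shearer's inequality. Thus $\int\cF(\pi;U)\,d\mathsf m\le\cF(\pi;V)$.
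\end{proof}

\section{Long-range order}\label{sec:order}

We now cut the Gibbs state into regions to which Proposition~\ref{prop:region} applies. Section~\ref{sec:clusters} defines the walls and bounds their energy. Section~\ref{sec:select} decides which of them to cut along, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.

\subsection{Clusters}\label{sec:clusters}
A block is \emph{correct} if it and all adjacent blocks have the same label $a\in\cA$. Otherwise it is \emph{incorrect}. The next lemma shows that a wall costs much more than the surface term in Proposition~\ref{prop:region}, since $\eta^{2/3}\gg\eta$.

\begin{lemma}[Energy of a wall]\label{lem:wall}
Let $B$ be incorrect, and let $B^+$ be the union of $B$ and its adjacent blocks. Then $\sum_{z\in B^+}h_z\ge c\,\eta^{2/3}L^2$.
\end{lemma}

\begin{proof}
Put $m=\sum_{z\in B^+}h_z$. By (H2), the cube $B^+$ contains at most $Cm$ cells with a state outside $\cA$, and at most $Cm$ faces between cells in different states. By the isoperimetric inequality in a cube, for each $a\in\cA$ the smaller of the sets $\{\sigma_z=a\}$ and $\{\sigma_z\ne a\}$ has at most $Cm^{3/2}$ cells. The second set has more than $\eta L^3$ cells, because $B$ is incorrect. If it is the smaller one for some $a$, the claim follows. Otherwise $|B^+|\le C(m^{3/2}+m)$, which also gives the claim.
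\end{proof}

The \emph{frame} is the set of blocks with a vanishing block coordinate. It has $O(M^2)$ blocks and its complement is a cube. Call two blocks \emph{linked} if their distance is at most $4$. The \emph{clusters} are the components, under linking, of the set formed by the frame and all incorrect blocks.

We will \emph{reveal} some of the clusters, together with the labels of all blocks within distance $2$ of them. Let $\Gamma$ be the set of blocks within distance $1$ of a revealed cluster. The connected components of its complement are the \emph{pieces}. Every unrevealed cluster lies in one piece. We first reveal the cluster that contains the frame. Each further step chooses a piece and a number $r$, and reveals all clusters of diameter at least $r$ in that piece. The following statement is proved in Appendix~\ref{app:clusters}.

\begin{lemma}[Geometry of the pieces]\label{lem:geom}
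At every stage, all blocks on the boundary of a piece $V$ have the same label $a_V\in\cA$. The number of blocks in $V$ with another label is at most $\sum_{\cC}(\diam\cC+5)^3$, where the sum runs over the clusters in $V$.
\end{lemma}

\subsection{Choice of the cuts}\label{sec:select}
We cannot reveal all clusters. Small ones occur with a positive density, and observing them has a cost proportional to the volume. Nor is it enough to reveal those above a fixed size, since a rare piece may be filled with smaller ones. We therefore let the threshold depend on the piece.

\begin{lemma}[Selection]\label{lem:select}
For every probability measure on configurations there is a revealing procedure with the following properties. Here $\cD$ denotes all revealed information, and $N$ is the expected number of blocks in revealed clusters.
\begin{enumerate}[(a)]
\item Given $\cD$, the expected number of blocks of a piece $V$ whose label is not $a_V$ is at most $C\eta\,\#V$.
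\item We have $\Ent(\cD)\le C_\eta N$.
\item The expected number of $z$ such that $\cD$ can be changed by altering the $27$ cells around $z$ is at most $C_\eta L^3N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $r_k=20^k-1$ for $k\ge0$. For a piece $V$, let $N_k$ be the expected number of blocks in clusters in $V$ of diameter at least $r_k$, conditional on everything revealed so far. Put $N_{-1}=\#V$. As long as there are a piece $V$ and some $k\ge0$ with
\[
N_k\ge\eta^{k+1}\#V ,
\]
we choose such a piece by a fixed rule, take the least such $k$, and reveal the clusters in $V$ of diameter at least $r_k$. Afterwards only smaller values of $k$ can occur inside $V$, so the procedure terminates. In each step
\begin{equation}\label{eq:step}
N_{k-1}\le N_k/\eta,\qquad e^{-20^k}\#V\le C_\eta N_k .
\end{equation}
The expected sum of the numbers $N_k$ over all steps is at most $N$.

(a) At the end, $N_k<\eta^{k+1}\#V$ for all $k\ge0$ and all pieces. By Lemma~\ref{lem:geom}, the expectation in question is at most $\sum_k(r_{k+1}+5)^3N_k\le C\eta\,\#V$.

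(b) There are at most $C^j$ choices for a cluster of $j$ blocks that contains a given block, including the labels around it. A cluster of diameter at least $r_k$ has $j\ge20^k/4$. Give an answer with $j$ blocks in total the weight $e^{-C'j}$. If $C'$ is large, the logarithm of the sum of all weights is at most $e^{-20^k}\#V$. By Gibbs' inequality and \eqref{eq:step}, the conditional entropy of the step is at most
\[
C'N_k+e^{-20^k}\#V\le C_\eta N_k .
\]
In the same way, the entropy of the first step is at most $C$ times the expected size of the cluster of the frame. The chain rule gives the claim.

(c) Let $B$ be the block of $z$, and suppose that altering the cells around $z$ turns $\sigma$ into $\sigma'$ and changes $\cD$. Correctness can change only within distance $2$ of $B$. Consider the first step whose answer changes. If it is the first step of the procedure, $B$ is within distance $6$ of the cluster of the frame. If it is a step with $k=0$, then $B$ is within distance $6$ of $V$.

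Let $k\ge1$. For $\sigma$ or for $\sigma'$, there is a cluster $\cC$ in $V$ of diameter at least $r_k$ within distance $6$ of $B$. Suppose that this happens for $\sigma'$. Outside the $2$-neighbourhood of $B$, the set $\cC$ is covered by clusters of $\sigma$ that come within distance $6$ of $B$. These are unrevealed and lie in $V$, because the earlier answers agree. As $\diam\cC\ge r_k$, one of them has diameter at least $r_k/2-6\ge r_{k-1}$. In either case, $B$ is within distance $6$ of a block counted by $N_{k-1}$. Summing over the steps and using \eqref{eq:step} proves the claim.
\end{proof}

\subsection{Proof of the main result}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\pi$ be the Gibbs state, and apply Lemma~\ref{lem:select} to its diagonal. Since $\cD$ is a function of $\sigma$, it defines a projective measurement. Let $\pi^\cD$ be the state conditioned on the outcome.

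The measurement leaves the diagonal part of the energy unchanged. It removes the matrix elements $\pi_{\sigma\sigma'}$ with $\cD(\sigma)\ne\cD(\sigma')$. By $2|\pi_{\sigma\sigma'}|\le\pi_{\sigma\sigma}+\pi_{\sigma'\sigma'}$ and Lemma~\ref{lem:select}(c), it changes $\sum_z\pi(Q_z)$ by at most $C_\eta\eps L^3N$. By subadditivity of the entropy,
\[
\Ent(\pi)\le\Ent(\cD)+\EE\Ent(\pi^\cD)\le C_\eta L^3N+\EE\sum_V\Ent(\pi^\cD_V),
\]
where $V$ runs over the pieces and we used Lemma~\ref{lem:select}(b) and $\EE|\Gamma|\le CL^3N$. Dropping the field energy in $\Gamma$, we arrive at
\begin{equation}\label{eq:main}
\ff|\T|\ge\EE\Big(\sum_V\cF(\pi^\cD;V)+\sum_{z\in\Gamma}\pi^\cD(h_z)\Big)-C_\eta\eps L^3N .
\end{equation}
By Lemmas~\ref{lem:geom} and \ref{lem:select}(a), Proposition~\ref{prop:region} applies to every piece with $\theta\le C\eta$. Moreover $\EE\sum_V\#\partial V\le CN$. Let $N_{\rm fr}$ be the number of blocks in the frame. All other revealed blocks are incorrect, so Lemma~\ref{lem:wall} bounds the second sum in \eqref{eq:main} from below. Using $\ff\le2\eps$, we obtain
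\[
0\ge c\,\eta^{2/3}L^2(N-N_{\rm fr})-C\eta L^2N-C_\eta\eps L^3N .
\]
For $\eta$ small, and $\eps$ small depending on $\eta$ and $L$, this implies
\begin{equation}\label{eq:few}
N\le2N_{\rm fr}=O(M^2).
\end{equation}

(i) Fix $z$. If the cells $y$ and $y+z$ do not lie in the same piece, then $y$ is within distance $C|z|$ of $\Gamma$. By \eqref{eq:few}, the expected fraction of such $y$ tends to zero. By Lemma~\ref{lem:select}(a), the expected fraction of cells that lie in a piece $V$ and differ from $a_V$ is at most $C\eta$. Since $\pi$ is translation invariant, (i) follows when $C\eta\le\delta$.

(ii) Let $\ff(\lambda)$ now denote a limit of the free energies per cell along a subsequence. It is concave. Fix $\lambda$ at which it is differentiable, and let $m=\ff'(\lambda)$, which is the limit of $\langle O(\sigma_0)\rangle_M$. Passing to a further subsequence, the expected fraction of the volume in pieces with $a_V\in\cA_1$ converges to some $p$, and $|m-p|\le C\eta$.

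Proposition~\ref{prop:region} holds for every state and every admissible value of the parameter. For small $t>0$, apply it to $\pi^\cD$ at $\lambda-t$ if $a_V\in\cA_1$, and at $\lambda+t$ if $a_V\in\cA_2$. Sum over the pieces, and use \eqref{eq:main} and \eqref{eq:few}. In the limit,
\[
p\,\ff(\lambda-t)+(1-p)\,\ff(\lambda+t)\le\ff(\lambda)-tp+C\eta t .
\]
Letting $t\to0$ gives $(1-2p)m\le-p+C\eta$, and hence $m(1-m)\le C\eta$. Wherever $\ff'$ exists, it is therefore within $C\eta$ of $0$ or of $1$.

On the other hand, (H1) and $h_0\ge0$ give $\ff(\lambda)=\min\{\lambda,0\}+O(\eps^2)$. So $\ff'$ takes a value near $1$ on $(-\eps,0)$ and a value near $0$ on $(0,\eps)$. Being monotone, it has a jump of size at least $1-C\eta$.
\end{proof}

\section{Applications}\label{sec:appl}

We apply Theorem~\ref{thm:main} to point charges and to point dipoles. In both cases we consider neutral configurations on tori with conducting boundary conditions, and limits are taken as in the theorem. The hypotheses (H1)--(H3) are verified in Appendix~\ref{app:examples}.

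\subsection{Ionic crystals}
Let $\Lambda_0$ be a lattice and write $Z=Z_{\Lambda_0,1,0}$. On a torus with $N_0$ sites, the charges $n_x$ have the Coulomb energy
\[
H_{\rm C}=\frac1{2N_0}\sum_{y\ne0}Z(y)\,|\hat n(y)|^2,\qquad\hat n(y)=\sum_xn_xe^{-2\pi iy\cdot x},
\]
where $y$ runs over the wave vectors of the torus modulo $\Lambda_0^*$. Let $H_{\rm hop}$ be the sum of the operators that exchange the charges on two sites differing by a basis vector.

\begin{corollary}[Ionic order and sublimation]\label{cor:ionic}
Suppose that $Z$ has exactly one minimizer $y_0$ modulo $\Lambda_0^*$, and that its Hessian at $y_0$ is positive definite. Let $\delta>0$, and let $T\ge0$ and $|\vartheta|$ be sufficiently small.
\begin{enumerate}[(i)]
\item For $n_x\in\{\pm1\}$ and $H=H_{\rm C}+\vartheta H_{\rm hop}$,
\[
\liminf_{M\to\infty}\ e^{2\pi iy_0\cdot x}\langle n_0n_x\rangle_M\ge1-\delta\qquad\text{for all }x\in\Lambda_0 .
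\]
\item For $n_x\in\{0,\pm1\}$ and $H=H_{\rm C}+\vartheta H_{\rm hop}-\mu\sum_xn_x^2$, the limiting fraction of occupied sites jumps by at least $1-\delta$ at a chemical potential $\mu$ within $\delta$ of $Z(y_0)/2$.
\end{enumerate}
The hypothesis holds on an open set of lattices that contains all orthorhombic ones.
\end{corollary}

Since $Z$ is even, $2y_0\in\Lambda_0^*$, and the phase in (i) is a sign. That minimizers of $Z$ determine the classical ground states is shown in \cite{BK}. The corollary shows that the same lattice sum determines the phase at positive temperature and in the presence of hopping. The model in (i) can also be read as a half-filled gas of charged hard-core bosons in a neutralizing background. For $\vartheta=0$, the model in (ii) is the lattice restricted primitive model, whose phase diagram on the simple cubic lattice was studied numerically in \cite{DS}. On that lattice reflection positivity is available \cite{FILS}. It is lost under a generic deformation.

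\subsection{Ferroelectrics}
Let $\Lambda$ be the simple, body-centred or face-centred cubic lattice, and let $\mathcal P$ be a finite set of unit vectors, such as the eight body diagonals. Each site carries a point dipole $p_x\in\mathcal P$ and a charge $n_x\in\{0,\pm1\}$. Let $H_{\rm es}$ be their full electrostatic energy, and let
\[
H=H_{\rm es}+J\sum_{\langle x,x'\rangle}|p_x-p_{x'}|^2+\mu\sum_xn_x^2+\sum_xQ_x ,
\]
with a sum over nearest neighbours. The terms $Q_x$ may describe tunnelling of the dipoles and hopping of the charges.

\begin{corollary}[Ferroelectric order]\label{cor:ferro}
There is $J_0$ such that for all $J,\mu\ge J_0$ and $\delta>0$, and all sufficiently small $T\ge0$ and $\|Q_0\|$,
\[
\liminf_{M\to\infty}\ \langle p_0\cdot p_x\rangle_M\ge1-\delta\qquad\text{for all }x\in\Lambda .
\]
\end{corollary}

\section{Outlook and Conclusions}\label{sec:outlook}

We have proved that the ground states of electrostatic lattice systems give rise to ordered phases at low temperature, that these phases are stable under quantum fluctuations, and that they are separated by first-order transitions. For ionic crystals, the hypothesis is a condition on a single Epstein zeta function, which can be examined with the methods of \cite{BB}.

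The argument is variational and gives less detailed information than a cluster expansion. It does not yield analyticity or a rate of decay for truncated correlations, so Debye screening inside the ordered phases remains to be proved. The main case left open is that of dipoles without carriers. There the flux through the boundary of a tile cannot be absorbed near the surface, and our bound on the temperature is not uniform as $\mu\to\infty$ in Corollary~\ref{cor:ferro}.

\appendix

\section{Field estimates and rounding}\label{app:field}

\begin{proof}[Proof of Lemma~\ref{lem:field}]
(a) The third derivatives of the Newtonian potential of $g_s$ are bounded and decay like $|x|^{-4}$. Their sum over the cells converges absolutely and uniformly in $\sigma$. Comparing Fourier coefficients shows that, up to sign, this sum is $\nabla^2E$.

(b) Comparison with an affine Taylor polynomial and (a) show that on a cube of side $r$,
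\[
\sup|E|\le C\big(r^{-3/2}\|E\|_{L^2}+r^2\big).
\]
Taking $r=L^{1/3}$ gives $|E|\le CL^{2/3}$ on $B$. By (a), $\nabla E$ obeys the same bound on $B$, and Taylor's formula gives the growth estimate.

Taking $r=1$ gives $e_z\le C\|E\|_{L^2(z)}$ whenever $e_z$ exceeds a fixed constant. These cells contribute at most $CL^{2/3+9/4}=o(L^3)$ to $\sum e_z^3$, and on the other cells $e_z^3\le Ce_z$. Finally, for $r\le1$ the Cauchy--Schwarz inequality gives
\[
\sum_{z\in B}e_z\le C\big(r^{-3/2}L^{21/8}+r^2L^3\big).
\]
We choose $r$ small depending on $\eta$, and then $L$ large.

(c) Up to translation, there are finitely many possible changes of $\rho_\sigma$. Each is the divergence of a periodized Schwartz field, and the change of $E$ is the orthogonal projection of that field onto gradients. Its $H^2$ norm on the torus is therefore at most $C$. The claim follows from the Sobolev inequality on each cell.
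\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
If one of the numbers is not an integer, then a second one is not either. Add a random amount with mean zero to the first and subtract it from the second, in such a way that one of them reaches its floor or ceiling and neither passes these values. This preserves the sum and all expectations. It lowers the expected product of the two chosen numbers, and preserves the expected product of any other two distinct numbers. After finitely many repetitions all numbers are integers.
\end{proof}

\section{Geometry of clusters}\label{app:clusters}

\begin{proof}[Proof of Lemma~\ref{lem:geom}]
We view the complement of the frame as a cube in the infinite lattice of blocks, and count everything outside it as part of the frame. The $2$-neighbourhoods of the clusters are connected and pairwise disjoint. For an unrevealed cluster $\cC$, let $\widehat\cC$ be its $2$-neighbourhood together with the finite components of the complement of that neighbourhood. These sets are nested or disjoint, and $\#\widehat\cC\le(\diam\cC+5)^3$.

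No revealed cluster lies in $\widehat\cC$. Otherwise consider the first step at which this happens. Before that step, $\widehat\cC$ lies in a single piece. A cluster enclosed by $\cC$ has smaller diameter than $\cC$, so $\cC$ would have been revealed in the same step. It follows that $\widehat\cC$ is disjoint from the $2$-neighbourhoods of all revealed clusters. In particular it lies in one piece $V$ and does not meet $\partial V$.

The blocks outside $\widehat\cC$ that are adjacent to it are at distance $3$ from $\cC$, so they are correct. They form a connected set, because the exterior boundary of a finite connected set is connected for this notion of adjacency \cite{Tim}. Hence they and all their neighbours have a common label. Assign this label to every block of $\widehat\cC$, for each maximal set $\widehat\cC$. This does not change the label of any block adjacent to the complement of $\widehat\cC$, and afterwards all blocks of $V$ are correct. Since $V$ is connected, they then have a common label $a_V$. The original labels differ from $a_V$ only inside the sets $\widehat\cC$.
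\end{proof}

\section{Verification of the hypotheses in the applications}\label{app:examples}

Fix a smooth radial function $0\le\chi\le1$, supported in the unit ball, with $\chi(0)=1$ and $1-\chi(y)^2\ge c|y|^2$ on that ball. For small $r>0$, let $\kappa$ be the Schwartz function with Fourier transform $\hat\kappa(y)=\chi(y/r)$. Then $(1-\hat\kappa^2)/|y|^2$ is smooth. We identify functions near $y=0$ with their periodic extensions.

\begin{proof}[Proof of Corollary~\ref{cor:ionic}]
Smear each charge with $\kappa$. The Coulomb energy of the smeared charges is $2\pi\int|E|^2$, and
\[
H_{\rm C}=2\pi\int|E|^2+\frac1{2N_0}\sum_yW(y)|\hat n(y)|^2+\frac{Z(y_0)}2\sum_xn_x^2,
\]
where
\[
W(y)=Z(y)-Z(y_0)-\frac{\hat\kappa(y)^2}{\pi V_{\Lambda_0}|y|^2}.
\]
The function $W$ is smooth and periodic. For $|y|\le r$ we have $W\ge cr^{-2}-C$, which is positive for small $r$, and elsewhere $W=Z-Z(y_0)$. So $W\ge0$, and its only zero is the nondegenerate one at $y_0$. Let $a_1,a_2,a_3$ be a basis of $\Lambda_0$. By the Morse lemma and a partition of unity, for small $c>0$,
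\[
\tfrac12W(y_0+y)=c\sum_{i=1}^3|1-e^{2\pi iy\cdot a_i}|^2+\sum_j|\hat k_j(y)|^2,
\]
with finitely many smooth periodic functions $\hat k_j$ that vanish at $0$. In terms of $\tau_x=e^{2\pi iy_0\cdot x}n_x$, the second term of $H_{\rm C}$ is therefore the sum over $x$ of
\[
c\sum_i|\tau_{x+a_i}-\tau_x|^2+\sum_j|(k_j*\tau)(x)|^2,
\]
where the kernels $k_j$ decay rapidly and have sum zero.

Take $\Lambda=2\Lambda_0$, and let $h_z$ be the sum of these terms over the eight sites of the cell $z$. Let $\cA$ consist of the cell states with constant $\tau$. Then \eqref{eq:local} and (H2) hold. So does (H1), because $\hat\kappa$ vanishes on $y_0+\Lambda_0^*$. We measure charge in units of $2$ in (i) and in units of $1$ in (ii), which gives (H3).

In (i) the last term of $H_{\rm C}$ is constant, and Theorem~\ref{thm:main}(i) applies. In (ii) we apply Theorem~\ref{thm:main}(ii), with $O$ the fraction of occupied sites in a cell and $\lambda=8(Z(y_0)/2-\mu)$.

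For an orthorhombic lattice and $y\notin\Lambda_0^*$,
\[
Z(y)=\int_0^\infty\Big(\prod_{i=1}^3\sum_{m\in\Z}e^{-\pi t|a_i|^2m^2}e^{2\pi im\,y\cdot a_i}-1\Big)\frac{dt}{\sqrt t}.
\]
By Jacobi's triple product, the $i$-th factor is positive and has a unique nondegenerate minimum at $y\cdot a_i=1/2$ modulo $1$. This gives the hypothesis. It persists under small deformations of the lattice, since $Z$ depends smoothly on the lattice away from $\Lambda_0^*$ and tends to $+\infty$ near $\Lambda_0^*$, locally uniformly in the lattice.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ferro}]
In Fourier space, $H_{\rm es}$ is a Hermitian form in $(\hat n(y),\hat p(y))$. Its entries are combinations of the functions $Z_{\Lambda,\nu,\alpha}(y)$ with $(\nu,|\alpha|)=(1,0),(3,0),(3,1),(5,2)$. Near $y=0$ the form equals
\[
\frac{|\hat n-2\pi i\,y\cdot\hat p|^2}{\pi V_\Lambda|y|^2}
\]
plus an analytic part, and the conducting boundary condition keeps only the analytic part at $y=0$. Put $g_{(n,p)}=n\kappa-p\cdot\nabla\kappa$. Then $H_{\rm es}-2\pi\int|E|^2$ is a quadratic form with a smooth symbol $W(y)$.

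The block of $W$ that couples $n$ to $p$ is odd in $y$. The block that couples $p$ to itself is even, and at $y=0$ it is a multiple of the identity by cubic symmetry. Since $|p_x|=1$, this multiple contributes a constant, which we drop. Choose a basis $a_1,a_2,a_3$ of nearest-neighbour vectors. By Taylor's formula and a partition of unity, the remaining form can be written as $v^*W_1(y)v$ with a smooth Hermitian matrix $W_1$, where
\[
v=\big(\hat n,\ ((1-e^{2\pi iy\cdot a_i})\hat p)_{i=1}^3\big).
\]
For large $J$ and $\mu$, adding the corresponding terms of $H$ makes this matrix uniformly positive. After subtracting a small multiple of the identity, it has a smooth square root. Up to a constant, $H-2\pi\int|E|^2-\sum_xQ_x$ is therefore the sum over $x$ of
\[
c\,n_x^2+c\sum_i|p_{x+a_i}-p_x|^2,
\]
of the remaining nearest-neighbour terms, and of squares of rapidly decaying linear combinations of charges and dipole differences. We take this as $h_x$, with $\cA=\{0\}\times\mathcal P$. A constant polarization has $\rho_\sigma=0$, because $y\hat\kappa(y)$ vanishes on $\Lambda^*$. Thus (H1)--(H3) hold, and Theorem~\ref{thm:main}(i) applies.
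\end{proof}

\end{document}
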